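\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{itemsep=0pt}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\mon}{\mathrm{Mon}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\prob}[1]{\mathrm{Pr}\left\{#1\right\}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\AC}{\mathsf{AC}}

\begin{document}
\title{Greedy in Constant Depth Can Beat Monotone Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Some monotone Boolean functions have small circuits of depth $O(\log^2 n)$ but only exponentially large monotone circuits. Whether this can happen in depth $O(\log n)$, or in some constant-depth model, has been an open problem. We show that it can. We give an explicit matroid on $n$ elements whose spanning sets are recognized by threshold circuits of polynomial size and constant depth, while monotone circuits need $2^{n^{1/6-o(1)}}$ gates. With the same tools, we obtain an exponential lower bound for an explicit matroid represented over the reals. This separates arithmetic circuits exponentially from monotone Boolean circuits.
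\end{abstract}

\section{Introduction and results}

A Boolean circuit is \emph{monotone} if all its gates are ANDs and ORs of fan-in two. For a monotone Boolean function $f$, let $\mon(f)$ be the least number of gates in a monotone circuit computing~$f$. We identify an input with its set of ones, write $n$ for the number of variables, and call a bound \emph{exponential} if it has the form $2^{n^{\Omega(1)}}$. We write $\log$ for the binary logarithm.

Razborov~\cite{razb-match} proved that $\mon(f)$ can be superpolynomial for a function computable in polynomial time, and Tardos~\cite{tardos} made this gap exponential. Since then, exponential gaps have been found for ever easier functions. G\"o\"os, Kamath, Robere and Sokolov~\cite{gkrs} found one in $\NC^2$, that is, in polynomial size and depth $O(\log^2 n)$. Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{cgrss} found one in logarithmic space. In smaller depth, the known gaps are weaker. Padding these examples gives only $2^{2^{\Omega(\sqrt{\log n})}}$ for functions in $\NC^1$, that is, in depth $O(\log n)$. In constant depth, a quasipolynomial gap was shown in~\cite{cgrss}.

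Cavalar, Bor\'em Fabris, Mukhopadhyay, Srinivasan and Yehudayoff~\cite[Section~1.3]{cfmsy} state the remaining problem: does some monotone function computable in a constant-depth model, or at least in depth $O(\log n)$, require monotone circuits of exponential size? They also ask whether it can be the function testing if a set of columns of a fixed matrix has full rank.

We answer both questions affirmatively. Our function lies in $\TC^0$, the class of functions with constant-depth, polynomial-size circuits made of negations and threshold gates of unbounded fan-in. Recall that $\TC^0\subseteq\NC^1$.

Let $q$ be a large prime, $n=q^2$ and $k=\lfloor (q\log q)^{1/3}/20\rfloor$. To every \emph{point} $(a,b)\in\F_q^2$ assign the vector
\[
v_{a,b}=(1,a,a^2,\ldots,a^{k-1},b)\in\F_q^{k+1}\,.
\]
These vectors define a matroid on the $n$ points. Its \emph{spanning function} $f_n$ accepts a set $x$ of points if and only if the vectors of these points span $\F_q^{k+1}$.

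\begin{thm}\label{thm:main}
The function $f_n$ belongs to logspace-uniform $\TC^0$, and
\[
\mon(f_n)=2^{\Omega\left(n^{1/6}/\log^{2/3}n\right)}\,.
\]
\end{thm}

In particular, \emph{formulas} with negations can be exponentially smaller than monotone \emph{circuits}. Our circuits do use threshold gates, and we leave open whether an exponential gap occurs within~$\AC^0$.

The closest earlier result is the bound $2^{n^{1/3-o(1)}}$ of~\cite{cfmsy} for spanning functions of binary codes with large distance and large dual distance. Those functions are evaluated by a general rank computation, which places them in~$\NC^2$. As in~\cite{cfmsy}, we test a circuit on sparse random sets and on random hyperplanes. The new ingredients are the matroid itself and a tail inequality (Lemma~\ref{lem:main}) for hyperplanes containing only a $1/q$ fraction of the elements. Graphs of polynomials were used in monotone complexity already by Andreev~\cite{andreev}. There they are the minimal accepted inputs, whereas here they are maximal rejected inputs.

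\paragraph{Relation to greedy algorithms}
Our proof resembles the argument by which Jukna and Seiwert~\cite{js19} separated greedy algorithms from pure dynamic programming. They take the bases of a matroid (spanning trees), so that the upper bound comes from the greedy algorithm. They then show that one gate of a monotone arithmetic circuit accounts for very few bases of a special form, by splitting into a ``rich'' case, settled by a tail inequality, and a remaining case, settled by counting.

We work with a matroid on which the greedy selection can be made in constant depth: pick $k$ points from the leftmost occupied columns, interpolate, and look for a point off the resulting curve. The selection is not monotone in the input, but by the exchange property the answer does not depend on it. The decomposition into rectangles used in~\cite{js19} is not available for Boolean circuits; indeed, the spanning function of the graphic matroid is connectivity, which has small monotone circuits. We use Razborov's method of approximations~\cite{razb-clique}.

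\paragraph{Finite fields versus the reals}
A real polynomial $P$ with nonnegative coefficients defines a monotone Boolean function $f_P$, which accepts a $0$-$1$ vector $x$ if and only if $P(x)>0$. A monotone arithmetic circuit for any positive power of $P$ has at least $\mon(f_P)$ gates. In~\cite{cfmsy}, a random real matrix is used to obtain a polynomial $P$ with small arithmetic circuits and $\mon(f_P)=n^{\Omega(\sqrt{\log n})}$. The authors ask whether this bound can be made exponential, whether the matrix can be explicit, and whether its columns can have $O(1)$ nonzero entries.

A hypergraph analogue of the spanning tree polynomial achieves all three at once. Call the $n=\binom{m}{6}$ six-element subsets $e$ of $[m]=\{1,\ldots,m\}$ \emph{edges}, and let $v_e\in\RR^m$ be the characteristic vector of~$e$. Consider the polynomial
\[
P_m(x)=\det\Big(\sum_e x_e v_ev_e^{\top}\Big)=\sum_{|B|=m}\det(v_e\colon e\in B)^2\prod_{e\in B}x_e\,,
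\]
where the second equality is the Cauchy--Binet formula. So $f_{P_m}$ accepts a set of edges if and only if their vectors span~$\RR^m$.

\begin{thm}\label{thm:real}
\[
\mon(f_{P_m})=2^{\Omega(m^{1/15})}\,.
\]
\end{thm}

An $m\times m$ determinant is an entry of a product of $O(m)$ matrices of dimension $m^{O(1)}$ with affine entries~\cite{mv}. Hence $P_m$ has arithmetic circuits of polynomial size. Evaluating this product in $16$ rounds, in groups of $O(m^{1/16})$ factors, also gives constant-depth arithmetic circuits of size $2^{O(m^{1/16}\log m)}$. After adding dummy variables, we obtain a polynomial $P$ with constant-depth, polynomial-size arithmetic circuits for which $\mon(f_P)$ is superpolynomial. This answers the superpolynomial version, though not the exponential version, of a further question in~\cite{cfmsy}.

\section{Proof of Theorem~\ref{thm:main}}

A \emph{column} is a set $\{a\}\times\F_q$, and a \emph{curve} is the graph $\{(a,g(a))\colon a\in\F_q\}$ of a polynomial $g$ of degree less than~$k$. A set $x$ fails to span exactly when some nontrivial equation $h(a)+\eta b=0$ with $\deg h<k$ holds at all its points. Considering the cases $\eta=0$ and $\eta\neq0$, we see that
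\begin{equation}\label{eq:span}
f_n(x)=1\iff\mbox{$x$ meets at least $k$ columns and is contained in no curve.}
\end{equation}

\begin{lem}\label{lem:upper}
The function $f_n$ belongs to logspace-uniform $\TC^0$.
\end{lem}

\begin{proof}
Consider a sum of $q^{O(1)}$ bits with fixed nonnegative integer weights of size $q^{O(1)}$. Two threshold gates determine whether this sum has a given value, and there are only $q^{O(1)}$ values. So every Boolean function of such a sum is computable in constant depth and polynomial size.

By \eqref{eq:span}, we reject if $x$ meets fewer than $k$ columns. Otherwise, we accept if some column holds two points of~$x$. In the remaining case, every occupied column $a$ holds one point $(a,b_a)$. Let $K\subseteq\F_q$ index the first $k$ occupied columns. The bits $s_a=[a\in K]$ are obtained by counting the occupied columns before~$a$. Exactly one curve passes through the points $(a,b_a)$ with $a\in K$; let $g$ be its polynomial. We have to accept if and only if $x$ contains a point $(c,b)$ with $c\notin K$ and $b\neq g(c)$.

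Fix a generator $\gamma$ of the multiplicative group of $\F_q$, and let $\mathrm{ind}(z)\in\{0,\ldots,q-2\}$ be the discrete logarithm of $z\neq0$ to the base~$\gamma$. For $c\notin K$, Lagrange's formula reads
\[
g(c)=\sum_{a\in K}b_a\gamma^{L_{a,c}}\,,\qquad\mbox{where}\qquad
L_{a,c}=\sum_{a'\notin\{a,c\}}s_{a'}\cdot\mathrm{ind}\Big(\frac{c-a'}{a-a'}\Big)\,.
\]
Each $L_{a,c}$ is a sum of the kind considered above. So, for all $a\neq c$ and $z\in\F_q$, we can compute the bit
\[
t_{a,c,z}=s_a\land\bigvee_{b\in\F_q}\big(x_{a,b}\land[b\gamma^{L_{a,c}}=z]\big)\,.
\]
For $c\notin K$, the value $g(c)$ is the residue modulo $q$ of $\sum_{a\neq c}\sum_z z\cdot t_{a,c,z}$, which is again such a sum. All weights and tables involve only numbers with $O(\log q)$ bits, and can be found by exhaustive search in logarithmic space.
\end{proof}

We turn to the lower bound, and first set up the method of approximations on an arbitrary ground set of $n\geq2$ elements. Fix an even integer $w\geq2$ and a number $\kappa\geq1$. Fix also a collection of \emph{admissible} sets which contains all singletons and is closed under taking subsets.

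A family $\f$ of sets \emph{accepts} a set $x$ if some member of $\f$ is contained in~$x$. The family is \emph{rich} if, for some $1\leq j\leq w$, it consists of more than $\kappa^j$ admissible sets, all of size~$j$. Given a random set $Y$, we call $C$ a \emph{kernel} of $\f$ if $C$ is a proper subset of some member of $\f$ and
\[
\prob{\mbox{$C\subseteq Y$ and $\f$ does not accept $Y$}}\leq n^{-3w}\,.
\]
This is a variant of Rossman's notion of a robust sunflower~\cite{rossman}. The next lemma is Razborov's method in essentially the form used in~\cite{ckr,cfmsy}. We include a proof because of the restriction to admissible sets.

\begin{lem}\label{lem:approx}
Let $f$ be a monotone Boolean function. Suppose that random sets $X$ and $Y$ satisfy the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item With probability at least $1/2$, we have $f(X)=1$ and all subsets of $X$ of size at most $w$ are admissible.
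\item $\prob{S\subseteq X}\leq(4\kappa)^{-|S|}$ for every set $S$.
\item $f(Y)=0$ always, and $\prob{S\subseteq Y}\geq n^{-w}$ for every admissible set $S$ of size at most $w$.
\item Every rich family has a kernel.
\end{enumerate}
Then $\mon(f)\geq2^w$.
\end{lem}

\begin{proof}
Take a monotone circuit with $s$ gates computing~$f$. We attach to each node an \emph{approximator}, which is a family of admissible sets of size at most $w/2$. A variable $x_e$ gets the family $\{\{e\}\}$. If the two inputs of a gate have approximators $\A$ and $\B$, then the approximator of the gate is built as follows.
\begin{enumerate}
\item For an OR gate, take $\A\cup\B$. For an AND gate, take all admissible sets $A\cup B$ with $A\in\A$ and $B\in\B$. Keep only the inclusion-minimal sets.
\item As long as the sets of some size form a rich family, add a kernel of that family, and again keep only the minimal sets.
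\item Delete all sets with more than $w/2$ elements.
\end{enumerate}
A kernel is a proper subset of a minimal set. So it is not accepted before it is added, and it stays accepted for the rest of Step~2. Hence no set is added twice, and Step~2 stops after at most $n^w$ rounds. Each round turns rejection of $Y$ into acceptance with probability at most $n^{-3w}$, so the whole step does this with probability at most $n^{-2w}$.

After Step~2, there are at most $\kappa^j$ sets of each size~$j$. By (b), Step~3 turns acceptance of $X$ into rejection with probability at most $\sum_{j>w/2}4^{-j}=2^{-w}/3$. Finally, Step~1 never accepts more inputs than the OR, respectively AND, of $\A$ and $\B$ does, and it agrees with this OR or AND on $X$ whenever the event in (a) occurs.

Suppose that the approximator of the output is empty. Then, whenever the event in (a) occurs, the circuit accepts $X$ and this approximator does not. Since the gates are monotone, $X$ must have been lost in Step~3 at some gate. Thus $s\cdot2^{-w}/3\geq1/2$.

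If the approximator of the output is nonempty then, by (c), it accepts $Y$ with probability at least $n^{-w}$, although the circuit rejects~$Y$. When this happens, $Y$ must have been gained in Step~2 at some gate. Thus $s\cdot n^{-2w}\geq n^{-w}$. In both cases, $s\geq2^w$.
\end{proof}

The main work lies in condition (d). Let $I$ be a finite set and $\Sigma$ an alphabet with $q\geq2$ letters. We again speak of points and columns of $I\times\Sigma$. A \emph{partial assignment} is a set with at most one point in each column. A random set $S$ is \emph{$\kappa$-spread} if $\prob{U\subseteq S}\leq\kappa^{-|U|}$ for every set~$U$.

\begin{lem}\label{lem:main}
Let $w\geq1$ and $k\geq2w$ be integers, and let $\kappa\geq2^{11}wkq$. Let $Y$ be the graph of a random function $I\to\Sigma$, any $k$ or fewer values of which are uniform and independent. Let $S$ be a $\kappa$-spread random partial assignment with at most $w$ points. Then, with probability at least $1-w2^{-k}$, the set $Y$ contains one of the possible values of~$S$.
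\end{lem}

Let us first see how this gives the lower bound in Theorem~\ref{thm:main}. Let $w$ be the largest even integer not exceeding $k/(7\log q)$, and put $\kappa=2^{11}wkq$. The admissible sets are the partial assignments in $\F_q\times\F_q$. To form $X$, pick $k+1$ distinct columns uniformly at random, and an independent uniform point in each of them. Let $Y$ be a uniformly random curve. By interpolation, any $k$ of its values are uniform and independent.

All subsets of $X$ are admissible, and $X$ lies on a curve with probability $1/q$. So (a) follows from~\eqref{eq:span}. We have $\prob{S\subseteq X}\leq((k+1)/q^2)^{|S|}$, and this gives (b) because
\[
4\kappa\cdot\frac{k+1}{q^2}\leq\frac{2^{14}wk^2}{q}\leq\frac{2^{14}k^3}{7q\log q}\leq\frac{2^{14}}{7\cdot20^3}<1\,.
\]
Condition (c) holds because $f_n$ rejects all curves, and $\prob{S\subseteq Y}=q^{-|S|}$ for admissible sets $S$ with $|S|\leq w$.

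For (d), take a rich family $\f$ of $j$-element sets, and write $\f_C=\{S\in\f\colon S\supseteq C\}$. Choose $C$ maximizing $|\f_C|\kappa^{|C|}$. The empty set gives a value larger than $\kappa^j$, while a member of $\f$ gives exactly~$\kappa^j$. So $C$ is a proper subset of some member. For a uniformly random $S\in\f_C$, the set $S\setminus C$ is $\kappa$-spread, by the maximality of~$C$. By Lemma~\ref{lem:main}, the probability that $Y$ contains none of the sets $S\setminus C$ is at most $w2^{-k}\leq wq^{-7w}\leq n^{-3w}$. Hence $C$ is a kernel.

Lemma~\ref{lem:approx} now yields $\mon(f_n)\geq2^w$, where $w=\Theta(q^{1/3}/\log^{2/3}q)$ and $q=\sqrt n$. It remains to prove Lemma~\ref{lem:main}.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
For a point $p$, let $\xi_p=q-1$ if $p\in Y$, and $\xi_p=-1$ otherwise; thus $\Ex\,\xi_p=0$. For a partial assignment $U$, put $\xi_U=\prod_{p\in U}\xi_p$ and $\mu(U)=\prob{U\subseteq S}$. Averaging over $S$ only, define
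\[
Z=\Ex_S\prod_{p\in S}(1+\xi_p)=1+Z_1+\cdots+Z_w\,,\qquad\mbox{where}\qquad Z_j=\sum_{|U|=j}\mu(U)\,\xi_U\,.
\]
If $Y$ contains no possible value of $S$, then $Z=0$, and hence $|Z_j|\geq2^{-j}$ for some~$j$. So it suffices to show that, for each $1\leq j\leq w$,
\begin{equation}\label{eq:tail}
\prob{|Z_j|\geq2^{-j}}\leq2^{-k}\,.
\end{equation}

We bound a moment of $Z_j$ whose order depends on~$j$. Let $r$ be the largest even integer with $jr\leq k$. Since $2j\leq k$, we have $r\geq2$, and so $2jr\geq j(r+2)>k$. Expanding the power gives
\begin{equation}\label{eq:moment}
\Ex\,Z_j^r=\sum_{U_1,\ldots,U_r}\mu(U_1)\cdots\mu(U_r)\cdot\Ex\,[\xi_{U_1}\cdots\xi_{U_r}]\,,
\end{equation}
where each $U_i$ ranges over partial assignments with $j$ points.

Call an occurrence of a point $p$ in $U_i$ \emph{new} if none of $U_1,\ldots,U_{i-1}$ meets the column of $p$, and \emph{old} otherwise. An old occurrence is \emph{repeated} if $p$ itself belongs to one of these earlier sets. Put $\lambda=32w$. Give cost $1/\lambda$ to each new occurrence, cost $\lambda q$ to each repeated one, and cost $\lambda$ to every other old one. Let $\cost_i$ be the product of the costs of the $j$ occurrences in~$U_i$. It depends only on $U_1,\ldots,U_i$.

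\begin{clm}\label{clm:term}
$\big|\Ex\,[\xi_{U_1}\cdots\xi_{U_r}]\big|\leq2^{jr}\,\cost_1\cdots\cost_r$.
\end{clm}

\begin{proof}
At most $jr\leq k$ columns are involved, so the expectation is a product of one factor per column. A column with just one occurrence has factor $0$, and then there is nothing to prove. So assume that each column involved has at least two occurrences. Exactly one of them is new. Hence there are at least as many old occurrences as new ones, and $\cost_1\cdots\cost_r\geq q^R$, where $R$ is the number of repeated occurrences.

Consider a column with $t$ occurrences of $d$ distinct points, whose multiplicities are $t_1,\ldots,t_d$. It has $t-d$ repeated occurrences, and $t_l-1\leq t-d$ for all~$l$. The set $Y$ has one uniformly distributed point in this column. So the absolute value of the factor of this column is at most
\[
1+\sum_{l=1}^d\frac{(q-1)^{t_l}}{q}\leq(1+d)\,q^{t-d}\leq2^tq^{t-d}\,.
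\]
The product of these bounds over all columns is $2^{jr}q^R$.
\end{proof}

\begin{clm}\label{clm:step}
For any fixed $U_1,\ldots,U_{i-1}$, we have $\sum_{U_i}\mu(U_i)\,\cost_i\leq16^{-j}$.
\end{clm}

\begin{proof}
Let $O$ be the union of the columns met by $U_1,\ldots,U_{i-1}$. It has at most $kq$ points, and at most $k$ of them lie in these earlier sets. So the costs which the points of $O$ would have in $U_i$ add up to at most $2\lambda kq\leq\kappa/32$.

Group the sets $U_i$ according to $V=U_i\cap O$, and let $v=|V|$. A set of at most $w$ points has at most $w^{j-v}$ subsets of size $j$ containing~$V$. Therefore
\[
\sum_{U_i\colon U_i\cap O=V}\mu(U_i)\leq w^{j-v}\mu(V)\leq w^{j-v}\kappa^{-v}\,.
\]
The points of $U_i\setminus V$ contribute the factor $\lambda^{-(j-v)}$ to $\cost_i$. The contribution of $V$, summed over all $v$-element sets $V\subseteq O$, is at most $(\kappa/32)^v$. Altogether,
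\[
\sum_{U_i}\mu(U_i)\,\cost_i\leq\sum_{v=0}^j32^{-v}\Big(\frac{w}{\lambda}\Big)^{j-v}=(j+1)\,32^{-j}\leq16^{-j}\,.\qedhere
\]
\end{proof}

Insert Claim~\ref{clm:term} into \eqref{eq:moment}, and use Claim~\ref{clm:step} to sum over $U_r$, then over $U_{r-1}$, and so on. This gives $\Ex\,Z_j^r\leq2^{jr}16^{-jr}=8^{-jr}$. Since $r$ is even, Markov's inequality yields
\[
\prob{|Z_j|\geq2^{-j}}\leq2^{jr}\cdot8^{-jr}=2^{-2jr}\leq2^{-k}\,,
\]
which is \eqref{eq:tail}.
\end{proof}

\begin{rem}
In~\cite{cfmsy}, the corresponding step combines robust sunflower bounds for product distributions, going back to Alweiss, Lovett, Wu and Zhang~\cite{alwz}, with Bazzi's theorem~\cite{bazzi} that limited independence fools DNFs. That route uses independence of order at least~$w^2$. Choosing a separate moment for each $Z_j$ reduces this to $O(w+\log(1/\epsilon))$ for failure probability $\epsilon$, at the price of a larger~$\kappa$. Level-by-level estimates for spread distributions also occur in lifting theorems; see~\cite{gpw}.
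\end{rem}

\section{Proof of Theorem~\ref{thm:real}}

We apply Lemma~\ref{lem:approx} to the ground set of all $n=\binom m6$ edges, where $m$ is large. Let $w$ be the largest even integer not exceeding $m^{1/15}$, and put
\[
k=\lceil19w\log m\rceil\,,\qquad\alpha=36w^2m^4\,,\qquad\beta=2^{16}wk\,,\qquad\kappa=\alpha\beta^6\,.
\]
For a set $S$ of edges, let $V(S)$ be the set of vertices covered by~$S$. We declare $S$ admissible if $|V(S')|>4.5\,|S'|$ holds for every nonempty $S'\subseteq S$.

Let $X$ consist of the edges obtained in $M=\lceil20m\ln m\rceil$ independent uniform draws. To form $Y$, color the vertices red and blue independently and uniformly, and take all \emph{balanced} edges, those with three vertices of each color. Random two-colorings were used to generate rejected inputs already in~\cite{razb-match}.

Condition (b) is immediate: $\prob{S\subseteq X}\leq(M/n)^{|S|}$, where $n/M=\Theta(m^5/\log m)$, while $\kappa=O(m^4w^{14}\log^6m)=o(n/M)$.

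\begin{clm}\label{clm:positive}
Condition \textup{(a)} holds.
\end{clm}

\begin{proof}
If $X$ has an inadmissible subset of size at most $w$ then, for some $j\leq w$, some $\lfloor4.5j\rfloor$ vertices contain $j$ of the draws. The probability of this is at most
\[
\sum_{j=1}^w m^{4.5j}M^j\Big(\frac{4.5w}{m}\Big)^{6j}=\sum_{j=1}^w\bigg(O\Big(\frac{w^6\log m}{\sqrt m}\Big)\bigg)^j=o(1)\,.
\]

Suppose now that the edges drawn so far span a subspace of codimension $c\geq1$. We show that the next draw enlarges this subspace with probability at least $c/(4m)$. The orthogonal complement projects onto some $c$ coordinates. So it contains a nonzero vector $u$ which is either constant or has at least $\max\{c,2\}$ distinct entries. In the first case, no $v_e$ is orthogonal to~$u$. In the second case, pick distinct vertices $a,b$ and a set $T$ of five further vertices, all uniformly at random. Whatever $a$ is, at least $c/2$ vertices $b$ have $u_b\neq u_a$. So, with probability at least $c/(2m)$, one of the edges $T\cup\{a\}$ and $T\cup\{b\}$ has its vector not orthogonal to~$u$. Both edges are uniformly distributed, so each of them has this property with probability at least $c/(4m)$.

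The expected number of draws needed to span $\RR^m$ is therefore at most $\sum_{c=1}^m4m/c\leq M/4$. By Markov's inequality, $X$ spans with probability at least~$3/4$.
\end{proof}

Admissible sets are useful because they can be balanced even after some colors have been prescribed.

\begin{clm}\label{clm:extend}
Let $S$ be admissible, and let $K$ be a set of vertices meeting each edge of $S$ at most once. Then every coloring of $K$ extends to a coloring of $K\cup V(S)$ in which all edges of $S$ are balanced.
\end{clm}

\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being trivial. At least $2|V(S)|-6|S|>3|S|$ vertices lie in exactly one edge of~$S$. So some edge $e\in S$ has four vertices lying in no other edge of $S$, and three of them are outside~$K$. Color $K\cup V(S\setminus\{e\})$ by the induction hypothesis. If any of the other three vertices of $e$ are still uncolored, color them arbitrarily. Then give our three vertices the three opposite colors.
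\end{proof}

With $K=\emptyset$, this gives $\prob{S\subseteq Y}\geq2^{-6w}\geq n^{-w}$ for admissible sets $S$ with $|S|\leq w$. Also, the $\pm1$ vector describing the coloring is orthogonal to $v_e$ for all $e\in Y$, so $Y$ never spans. Thus condition (c) holds.

The events $e\in Y$ are not independent, so we will apply Lemma~\ref{lem:main} to the colors of the vertices. For this, we make a family spread in its edges and in its vertices at the same time.

\begin{clm}\label{clm:kernel}
Condition \textup{(d)} holds.
\end{clm}

\begin{proof}
Let $\f$ be a rich family of $j$-element sets. For a set $C$ of edges and a set $K$ of vertices, let
\[
\f_{C,K}=\{S\in\f\colon C\subseteq S\mbox{ and }K\subseteq V(S)\}\,.
\]
Choose $C$ and $K$ maximizing $|\f_{C,K}|\,\alpha^{|C|}\beta^{|K|}$. The maximum is at least $|\f|>\kappa^j$, whereas a pair with $C\in\f$ gives at most $\alpha^j\beta^{6j}=\kappa^j$. So $C$ is a proper subset of a member of $\f$, and $|K|\leq6w$. Maximality also has the following consequences.
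\begin{enumerate}[label=(\roman*)]
\item $V(C)\subseteq K$, since adding a vertex of $V(C)$ to $K$ does not change $\f_{C,K}$.
\item An edge $e\notin C$ belongs to at most a $1/\alpha$ fraction of the sets in $\f_{C,K}$.
\item A set $W\subseteq[m]\setminus K$ is contained in $V(S)$ for at most a $\beta^{-|W|}$ fraction of the sets $S\in\f_{C,K}$.
\end{enumerate}
Call $S\in\f_{C,K}$ \emph{clean} if every edge of $S\setminus C$ meets $K$ at most once. At most $\binom{6w}{2}m^4\leq\alpha/2$ edges have two or more vertices in~$K$. By (ii), at least half of the sets in $\f_{C,K}$ are clean.

By (i), the colors on $K$ determine whether $C\subseteq Y$. Condition on any coloring of $K$ for which this inclusion holds. For each clean set $S$, Claim~\ref{clm:extend} applied to $S\setminus C$ gives a coloring $\pi_S$ of $V(S)\setminus K$ which, together with the colors on $K$, balances all edges of~$S$. View $\pi_S$ as a partial assignment with at most $6w$ points in $([m]\setminus K)\times\{\mbox{red},\mbox{blue}\}$. For a uniformly random clean set $S$ and every nonempty partial assignment $U$, property (iii) gives
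\[
\prob{U\subseteq\pi_S}\leq2\beta^{-|U|}\leq(\beta/2)^{-|U|}\,.
\]
The colors outside $K$ are still uniform and independent. Since $k\geq12w$ and $\beta/2\geq2^{11}\cdot6w\cdot k\cdot2$, Lemma~\ref{lem:main} applies with $q=2$ and with $6w$ in place of~$w$. So, except with probability
\[
6w\cdot2^{-k}\leq6w\cdot m^{-19w}\leq m^{-18w}\leq n^{-3w}\,,
\]
the random coloring extends some $\pi_S$, and then $S\subseteq Y$. This holds under each conditioning, so $C$ is a kernel of~$\f$.
\end{proof}

All four conditions of Lemma~\ref{lem:approx} hold, and hence $\mon(f_{P_m})\geq2^w=2^{\Omega(m^{1/15})}$.\qed

\end{document}
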